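\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{rem*}{Remark}
\newtheorem*{grem}{General remarks}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
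\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Norms and the fibration method over function fields]
{On square-free norms among the values of a binary form and the fibration method over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Harpaz and Wittenberg on locally split values over every global function field whose constant field is large in terms of the degrees involved. The polynomials and the splitting fields only have to be separable. This yields the fibration method for rational points over such fields, with non-split fibres of any degree and without an abelianness assumption.
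\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a global field and let $P=\prod_iP_i\in k[t]$ be a separable polynomial with monic irreducible factors $P_i$. Write $K_i=k(\theta_i)=k[t]/(P_i)$, and let $L_i/K_i$ be finite separable extensions. Harpaz and Wittenberg \cite[Conjecture 9.1]{HW} conjecture, for number fields, that under natural local conditions one can find $t_0\in k$ such that every prime dividing $t_0-\theta_i$ has a prime of degree one above it in $L_i$. They show that the fibration method for rational points follows from this statement.

For $k=\mathbb{Q}$ and linear $P_i$, the conjecture is a consequence of Matthiesen's theorem \cite{Mat} on square-free values of norm forms, which refines \cite{BM}. Further cases are due to Browning and Schindler \cite{BS}, to Shute \cite{Shute}, and to Achenjang and Woo \cite{AW}; see also \cite{HWW}. In these unconditional results every $P_i$ has degree at most $3$. Even Schinzel's hypothesis is only known to give the conjecture for extensions $L_i/K_i$ that are abelian or close to abelian.

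Over a function field with $q$ constants, the work of Bender and Wittenberg \cite{BW} and of Entin \cite{Entin} produces prime values of polynomials of any degree. There $q$ has to grow with the height of the data, and hence with the quality of any approximation that is imposed. For fixed large $q$, Sawin and Shusterman \cite{SS} obtain prime values of quadratic polynomials, and Tanimoto \cite{Tan} counts points on certain quartic del Pezzo surfaces.

The purpose of this paper is to prove the conjecture for fixed large $q$, in all degrees and for arbitrary Galois groups. From now on $k=\FF_q(C)$ is the function field of a smooth, projective, geometrically connected curve. Its characteristic $p$ is arbitrary.

\begin{theorem}\label{t:split}
For all $n,h\geq1$ there is a constant $q_0(n,h)$ with the following property. Suppose that $q\geq q_0(n,h)$, that $\deg P\leq n$ and that $[L_i:K_i]\leq h$. Let $S$ be a finite set of places of $k$ outside which the $L_i/K_i$ are unramified. Let $b_i\in K_i^*$ be a local norm from $L_i$ at all places outside $S$, for instance an $S$-unit. For $v\in S$ let $t_v\in k_v$ satisfy
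\begin{equation}\label{eq:local}
t_v-\theta_i\in b_i\,N_{L_i/K_i}(L_i\otimes_kk_v)^*\quad\text{for all }i.
\end{equation}
Then there exists $t_0\in k$ such that
\begin{enumerate}
\item $t_0$ is as close as we wish to $t_v$ for each $v\in S$;
\item if $w$ is a place of $K_i$ outside $S$ with $w(t_0-\theta_i)>0$, then $w(t_0-\theta_i)=1$ and $L_i$ has a place of degree one over $w$.
\end{enumerate}
\end{theorem}

The proof gives $q_0(n,h)=(2hn)^{O(hn^4)}$. Thus $q_0$ is independent of the genus of $C$, of the coefficients of $P$, of the ramification of the $L_i$, which may be wild, and of the approximation in (1).

The corresponding fibration theorem is the following analogue of \cite[Theorem 9.17]{HW}. A fibre is \emph{split} if it contains a geometrically integral open subscheme. Hilbert subsets are understood to be defined by \'etale covers.

\begin{theorem}\label{t:fib}
Let $X$ be a smooth, projective, geometrically integral variety over $k$, and let $f:X\to\PP^1_k$ have smooth, geometrically integral generic fibre. Let $\Sigma\subset\AA^1_k$ be a finite \'etale subscheme of degree at most $n$. Assume that the fibres outside $\Sigma$ are split and that every fibre over $\Sigma$ has a non-empty smooth locus, with at most $h'$ geometric components. Let $B\subset\Br(X\setminus f^{-1}(\Sigma))$ be a finite subgroup of order prime to $p$, and suppose that $q\geq q_0(n,h'\#B)$.

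If $X_c(k)$ is dense in $X_c(\AA_k)^B$ for every rational point $c$ of a Hilbert subset of $\PP^1_k$, then $X(k)$ is dense in $X(\AA_k)^{\Br(X)}$.
\end{theorem}

By \cite{dJS}, the smooth loci are non-empty whenever the generic fibre is separably rationally connected. The case $B=0$ covers fibrations whose smooth fibres satisfy the Hasse principle and weak approximation. Examples are conic bundles, Severi--Brauer fibrations, and models of $N_{E/k}(\x)=P(t)$ for an extension $E/k$ of degree $m$ whose Galois closure has group $S_m$.

As in \cite{Mat}, we obtain Theorem \ref{t:split} from an asymptotic formula for a square-free representation function. Suppose that $\deg P=n\geq2$, and put
$$
K=\prod_iK_i=k[\theta],\qquad L=\prod_iL_i,\qquad F(x,y)=N_{K/k}(x-\theta y).
$$
Call a finite, non-empty set $S$ of places \emph{large} if $\cO_{K,S}=\cO_S[\theta]$ is \'etale over $\cO_S$, if $\cO_{L,S}$ is \'etale and monogenic over $\cO_{K,S}$, and if some derivation $\partial$ of $k$ has no zeros or poles outside $S$. Every sufficiently big finite set is large.

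\begin{definition}
For an ideal $\Delta$ of $\cO_{K,S}$, let $r(\Delta)$ be the number of ideals of $\cO_{L,S}$ with norm $\Delta$. For $x,y\in\cO_S$, let $\Delta(x,y)=(x-\theta y)\cO_{K,S}$ and
$$
r^*(x,y)=\mu^2\big(F(x,y)\cO_S\big)\,r(\Delta(x,y)).
$$
\end{definition}

Fix $v_0\in S$, elements $t_v\in k_v$ with $P(t_v)\neq0$ for $v\in S$, and an integer $e$. Let $\cX(d)$ be the set of $(x,y)\in\cO_S^2$ such that
$$
v_0(y)=-d,\qquad v(y)=0\quad(v\in S\setminus\{v_0\}),\qquad v(x/y-t_v)\geq e\quad(v\in S).
$$
With $H=d\deg v_0$ we have $\#\cX(d)\asymp q^{2H}$ for large $d$.

\begin{theorem}\label{t:count}
Suppose that $q\geq q_0(n,h)$, that $S$ is large and that $e$ is sufficiently large. As $d\to\infty$ through multiples of $h!$,
$$
\frac1{\#\cX(d)}\sum_{(x,y)\in\cX(d)}r^*(x,y)=\beta_S\prod_{v\notin S}\beta_v+O\big(q^{-H/(128n^3)}\big).
$$
Here, with $r_v^*$ denoting the factor of $r^*$ at $v$ and with $\fp$, $\fP$ running over primes of $K$, $L$,
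$$
\beta_v=\prod_{\fP\mid v}\big(1-|\fP|^{-1}\big)\prod_{\fp\mid v}\big(1-|\fp|^{-1}\big)^{-1}\int_{\cO_v^2}r_v^*.
$$
The constant $\beta_S\geq0$ is positive if there are $b_i$ as in Theorem \ref{t:split} satisfying \eqref{eq:local}.
\end{theorem}

The sum has about $q^{2H}$ terms, while $F$ takes values of size $q^{nH}$. For large $n$ it is therefore far out of reach of a sieve. What replaces the orthogonality to nilsequences in \cite{Mat} is a vanishing theorem, which we now describe.

Let $\Xi\to\Theta\xrightarrow{\pi}C$ be the smooth projective curves attached to $L\supset K\supset k$, and let a superscript $\circ$ denote the part over $C\setminus S$. Over $\Fb$, let $\Theta_a$ be the components of $\Theta$. Let $\Gamma_a$ be the monodromy group of $\Xi^\circ$ over $\Theta_a^\circ$, acting on the fibre $\Omega_a$, and let $\hat\Theta_a\to\Theta_a$ be the associated Galois cover. For a multidegree $\bN=(N_a)$, the variety of effective divisors
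$$
\Theta^{(\bN)}=\prod_a\Sym^{N_a}\Theta_a^\circ
\quad\text{is the quotient of}\quad
\prod_a(\hat\Theta_a^\circ)^{N_a}
\quad\text{by}\quad
\Gamma_{\bN}=\prod_a\Gamma_a\wr S_{N_a}.
$$
If $\mathrm{pr}$ is the quotient map and $\ell\neq p$, a representation $\rho$ of $\Gamma_\bN$ defines the sheaf $\cF_\rho=(\mathrm{pr}_*\Ql\otimes\rho)^{\Gamma_\bN}$. Let $W$ be the permutation representation on $\prod_a\Omega_a^{N_a}$. Then $\cF_W$ is the direct image of $\Ql$ under the norm map from divisors on $\Xi^\circ$, so that its trace function is $r$.

\begin{definition}
For a linear character $\chi$ of $\Gamma_a$, let $\chi^{\otimes j}$ be the corresponding character of $\Gamma_a\wr S_j$ that is trivial on $S_j$. An irreducible constituent $\boxtimes_a\rho_a$ of $W$ is \emph{$R$-deep} if, for some $a$ with $N_a>R$, the restriction of $\rho_a$ to $\Gamma_a\wr S_{N_a-R}$ contains no character $\chi^{\otimes(N_a-R)}$. A direct sum of such representations is also called $R$-deep.
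\end{definition}

The pairs in $\cX(d)$ with $F(x,y)$ square-free outside $S$ are the $\FF_q$-points of an open subset $U_d$ of a vector space. The divisor $\Delta(x,y)$ defines a morphism $U_d\to\Theta^{(\bN)}$, where $N_a=[\Theta_a:C]H+O(1)$, and we pull back $\cF_\rho$ along it.

\begin{theorem}\label{t:vanish}
Suppose that $S$ is large and that $e$ is sufficiently large. If $R\leq H/4$ and $\rho$ is $R$-deep, then
$$
H^i_c(U_d\otimes\Fb,\cF_\rho)=0\qquad\text{for}\quad i>2\dim U_d-\frac R{2n}+O(1),
$$
where the implied constant is independent of $d$, $R$ and $\rho$.
\end{theorem}

The point is that the slope $1/(2n)$ depends on nothing but $n$.

\begin{grem}
The conjecture over number fields is not proved here, and neither is the case of small $q$ or of inseparable $P_i$. Theorem \ref{t:vanish} holds for all $q$. A large constant field is needed to make its saving outweigh Betti numbers that grow exponentially in $H$.

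The strategy of treating factorisation functions as sheaves, and of combining the vanishing of high cohomology with Katz's bound \cite{Katz}, is that of Sawin \cite{Saw1,Saw2}. Lemma \ref{l:ambient} is a variant of Deligne's vanishing theorem in the appendix to \cite{Dr1}. Lemma \ref{l:typeI} is a form of the theory of character polynomials; cf.\ \cite{CEF}. The finite models in Section \ref{s:proof} are inspired by \cite{Dr2}, and the deduction of Theorem \ref{t:fib} follows \cite{HW}. The new ingredient is the induction that proves Proposition \ref{p:main}.
\end{grem}

\section{Local factors and the deduction of Theorems \ref{t:split} and \ref{t:fib}}\label{s:local}

We begin by evaluating the local factors. Throughout, we may assume that $q\geq2n$.

For $v\notin S$ let $q_v$ be the size of the residue field and $\omega_v$ the number of primes $\fp\mid v$ of relative degree one. For these primes put
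$$
\alpha_v=\frac{(q_v-1)(q_v+1-\omega_v)}{q_v^2},\qquad
\nu(\fp)=\nu_v=\frac{q_v-1}{q_v+1-\omega_v}.
$$
Extend $\nu$ multiplicatively to ideals whose norm to $k$ is square-free, and by zero to all other ideals.

\begin{lemma}\label{l:beta}
We have $\int r_v^*=\alpha_v\big(1+\sum_{\fp\mid v}\nu(\fp)r(\fp)/q_v\big)$. In particular $\beta_v>0$ and $\beta_v=1+O(q_v^{-2})$, so that $\prod_v\beta_v>0$.
\end{lemma}

\begin{proof}
The reduction of $F$ has $\omega_v$ rational roots, all simple, and $v(F(x,y))\geq2$ when $(x,y)$ is not primitive. Hence $F$ is a unit on a subset of $\cO_v^2$ of measure $\alpha_v$. The set on which $v(F)=1$ and a given $\fp$ of degree one divides $x-\theta y$ has measure $(q_v-1)^2q_v^{-3}=\alpha_v\nu_v/q_v$. This gives the formula. Finally, $\alpha_v=1-\omega_v/q_v+O(q_v^{-2})$, and $\sum\nu(\fp)r(\fp)$ differs by $O(1/q_v)$ from the number of primes $\fP\mid v$ of degree one.
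\end{proof}

\begin{proof}[Proof of Theorem \ref{t:split} assuming Theorem \ref{t:count}]
Adding linear factors with trivial $L_i$, we may assume that $\deg P=n\geq2$. We may also assume that $S$ is large. Indeed, at each new place $v$ we take for $t_v$ an $h!$-th power of very negative valuation. Then $t_v-\theta_i$ is a unit times $t_v$, so \eqref{eq:local} holds, and (2) is vacuous above $v$ once $t_0$ is close to $t_v$.

By Theorem \ref{t:count} and Lemma \ref{l:beta}, for every large $e$ some $(x,y)\in\cX(d)$ has $r^*(x,y)>0$. Take $t_0=x/y$. If $w(t_0-\theta_i)>0$ with $w$ outside $S$, then $w$ divides the square-free ideal $\Delta(x,y)$, which is a norm. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fib} assuming Theorem \ref{t:split}]
Let $P=\prod P_i$ define $\Sigma$. In the fibre over $P_i=0$ choose a smooth connected open subset $Y_i$. After shrinking $Y_i$, the residues of $B$ define a connected \'etale cover $Y_i'\to Y_i$ of degree at most $\#B$. Let $L_i$ be the algebraic closure of $K_i$ in the function field of $Y_i'$. It is separable of degree at most $h'\#B$.

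Put $X^\circ=f^{-1}(\AA^1\setminus\Sigma)$. Let $B'\subset\Br(X^\circ)$ be generated by $B$ and the classes $\mathrm{Cor}_{K_i/k}(\chi,t-\theta_i)$, where $\chi$ runs over the characters of $K_i$ that are split by $L_i$. Take a point of $X(\AA_k)^{\Br(X)}$ and a finite set $S_0$ of places, which we may enlarge at will. Harari's formal lemma \cite[Corollaire 2.6.1]{Har} yields a finite set $S\supset S_0$ and points $x_v\in X^\circ(k_v)$, $v\in S$, close to the given ones for $v\in S_0$, such that
\begin{equation}\label{eq:formal}
\sum_{v\in S}\inv_v\beta(x_v)=0\qquad(\beta\in B').
\end{equation}
We may take the $x_v$ in smooth fibres.

Let us justify this use of the lemma in characteristic $p$. Its proof requires that each $\beta\in B'\setminus\Br(X)$ be non-zero on $X^\circ(k_v)$ for infinitely many $v$. The $p$-part of $\beta$ is split by a separable extension of $k$, so $\beta$ has a residue along every divisor. By purity \cite{Ces}, one of these residues is non-zero. Spread out over $C$ and apply Chebotarev's theorem to that divisor. We find closed points, above infinitely many $v$ and with the same residue field as $v$, at which the residue is non-zero. An $\cO_v$-point that meets the divisor transversally at such a point has non-zero invariant.

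Put $t_v=f(x_v)$. By \eqref{eq:formal} and class field theory, the id\`ele with components $t_v-\theta_i$ at $v\in S$ and $1$ elsewhere is the product of some $b_i\in K_i^*$ and the norm of an id\`ele of $L_i$. So Theorem \ref{t:split} applies and gives $c=t_0$. We can force $c$ into the Hilbert subset by congruences at finitely many further places at which $P(c)$ is a unit \cite[\S13.3]{FJ}; condition \eqref{eq:local} is automatic there.

It remains to find $(x'_v)\in X_c(\AA_k)^B$ with $x_v'$ close to $x_v$ for $v\in S$. For $v\in S$ we use the implicit function theorem. Let $v\notin S$, with $S_0$ large enough for spreading out and for the Lang--Weil estimates. If $c$ does not meet $\Sigma$ modulo $v$, the reduction of $X_c$ is split. One of its smooth points lifts to $x_v'$, and $B$ vanishes at $x_v'$. Otherwise $w(c-\theta_i)>0$ for some $w\mid v$, and by (2) the reduction of $Y_i'$ has a point over the residue field of $v$. Its image is a smooth point of the reduction of $X_c$ at which all residues of $B$ are trivial. So $B$ again vanishes at any lift $x_v'$. Together with \eqref{eq:formal}, this completes the proof.
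\end{proof}

\section{Factorisation functions in arithmetic progressions}\label{s:progressions}

In this section we split $r$ into a truncated divisor sum and a deep part, and we compute mean values over ray classes.

Let $\hat C\to C$ be a Galois cover over $\Fb$, \'etale outside $S$, that dominates every $\hat\Theta_a$. Fix $m$ so large that $m\geq2\delta+2$ for every different exponent $\delta$ of $\hat C/C$, and that $\fm=m\pi^*S$ exceeds the conductor of each linear character of each $\Gamma_a$. Let $\Pic_\fm$ be the generalised Picard scheme of $\Theta$ with modulus $\fm$. A \emph{ray class} is a fibre of $\Theta^{(\bN)}\to\Pic_\fm$. It consists of the sections of a line bundle with prescribed restriction to $\fm$, and it is an affine space of the expected dimension when the $N_a$ are large. The same applies to $\Xi$, with the pull-back of $\fm$.

Under addition of divisors, the direct image of $\cF_\sigma\boxtimes\cF_\tau$ is the sheaf of the representation induced from $\sigma\boxtimes\tau$. On pairs of disjoint divisors, the inverse image of $\cF_\rho$ is the sheaf of the restriction of $\rho$. Moreover,
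\begin{equation}\label{eq:restrict}
\rho\text{ is $R$-deep and }0\leq N_a-N_a'\leq M\leq R\quad\Longrightarrow\quad\rho|_{\Gamma_{\bN'}}\text{ is $(R-M)$-deep}.
\end{equation}

\begin{lemma}\label{l:ambient}
There is a constant $J$, independent of $\bN$, such that $R\Gamma_c(c,\cF_\rho)=0$ for every $J$-deep $\rho$ and every ray class $c$ over $\Fb$.
\end{lemma}

\begin{proof}
By the K\"unneth formula we may assume that $\Theta$ is connected and that $\rho$ is an irreducible representation of $\Gamma\wr S_N$. Let $g=\dim\Pic_\fm$. We bound the degrees in which cohomology can occur from both sides.

Consider the variety of divisors on $\Xi^\circ$ with norm in $c$, and fix their degrees on the components of $\Xi$. The condition on the norm involves only ray classes. Using the components on which the degree is large, we see that each piece is a bundle of affine spaces of dimension $N-O(1)$. As $\rho$ occurs in $W$, it follows that
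\begin{equation}\label{eq:low}
H^i_c(c,\cF_\rho)=0\qquad\text{for }i<2N-O(1).
\end{equation}

Next fix a large $j$, and let $c'$ be a ray class of degree $j$. We claim that the monodromy group $G\subset\Gamma\wr S_j$ over the reduced divisors in $c'$ contains all conjugates of the transposition $(1\,2)$. The class $c'$ contains a divisor with one double point and no other multiple point. The incidence variety $\{(\Delta,y):y\in\Delta\}$ is smooth, so it has a single branch at that double point. Hence the local monodromy is a conjugate of $(1\,2)$. Further, the variety of triples consisting of $\Delta$ and two points of $\hat\Theta^\circ$ above distinct points of $\Delta$ is irreducible. So $G$ acts transitively on the conjugates of $(1\,2)$, and the claim follows.

The quotient of $\Gamma\wr S_j$ by the group these conjugates generate is $\Gamma^{\rm ab}$. Call an irreducible representation $\sigma$ \emph{oscillating} if it is not of the form $\chi^{\otimes j}$. Such a $\sigma$ has no $G$-invariants, and hence $H_c^{2(j-g)}(c',\cF_\sigma)=0$.

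Choose $b$ maximal such that $N-bj\geq j$ and such that the restriction of $\rho$ to $(\Gamma\wr S_j)^b\times(\Gamma\wr S_{N-bj})$ has a constituent $\sigma_1\boxtimes\dots\boxtimes\sigma_b\boxtimes\sigma_0$ with $\sigma_1,\dots,\sigma_b$ oscillating. If $N-bj\geq2j$, maximality shows that transpositions act trivially in $\sigma_0$. Then $\sigma_0=\chi^{\otimes(N-bj)}$, and so $bj>J$. In either case $b>J/j-2$.

Now $R\Gamma_c(c,\cF_\rho)$ is a direct summand of the cohomology of $\boxtimes_i\cF_{\sigma_i}$ on the variety of tuples $(\Delta_0,\dots,\Delta_b)$ with sum in $c$. Fibring this variety over the ray classes of $\Delta_1,\dots,\Delta_b$, we find that the cohomology vanishes in degrees above
$$
2bg+b\big(2(j-g)-1\big)+2(N-bj-g)=2N-2g-b.
$$
For large $J$ this and \eqref{eq:low} cover all degrees.
\end{proof}

We now bring in Frobenius. It lifts to a map $\Phi$ of $\coprod_a\hat\Theta_a$ that normalises the Galois groups and induces bijections between the sets $\Omega_a$. If $\bN$ is Frobenius invariant, $\Phi$ therefore acts on $W$ and normalises $\Gamma_\bN$. An element $g$ of the coset $\Gamma_\bN\Phi$ permutes the $N=\sum N_a$ coordinates. The \emph{type} of one of its cycles records the components visited, the length, and the conjugacy class of the return map. The types of the cycles determine $g$ up to conjugation by $\Gamma_\bN$. The trace function of a $\Phi$-stable $\rho\subset W$ at a divisor $\Delta$ is the average of $\operatorname{tr}(g\mid\rho)$ over those $g\in\Gamma_\bN\Phi$ that fix a chosen point above $\Delta$. If $\Delta$ is reduced, then $g$ is unique and its cycles correspond to the primes of $\Delta$.

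From now on $\bN$ is the multidegree of the divisors $\Delta(x,y)$ with $(x,y)\in\cX(d)$, so that $N=nH+O(1)$. We write $X\lesssim Y$ if $|X|\ll C_0^HY$ with $C_0=(2hn)^{O(hn)}$. The exponent has an absolute implied constant, while the constant in $\ll$ may depend on all data except $d$. For the rest of this section and the next, put
$$
R=\lfloor H/(16n^2)\rfloor.
$$
Write $W=W^\sharp\oplus W^\flat$, where $W^\flat$ is the sum of the $R$-deep constituents. Both summands are $\Phi$-stable. We obtain a decomposition $r=r^\sharp+r^\flat$ into functions bounded by $\dim W\leq h^N$.

\begin{lemma}\label{l:typeI}
On reduced divisors of multidegree $\bN$ we have
$$
r^\sharp(\Delta)=\sum_\chi\chi(\Delta)\sum_{\substack{\fd\leq\Delta\\ \deg\fd\leq nR}}\lambda_\chi(\fd),
$$
where $\chi$ runs over $O(1)$ ray class characters modulo $\fm$ and $\lambda_\chi(\fd)\lesssim1$.
\end{lemma}

\begin{proof}
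Each constituent of $W^\sharp$ contains an eigenvector for $\prod_a\Gamma_a\wr S_{N_a-R}$ with character $\boxtimes_a\chi_a^{\otimes(N_a-R)}$. The tuple $\chi=(\chi_a)$ is determined by the constituent. Indeed, two such eigenvectors have non-orthogonal translates, and since $N_a>2R$ the two conjugate subgroups share a copy of each $\Gamma_a$. Thus $W^\sharp=\bigoplus_\chi W_\chi$.

Only the $\Phi$-invariant $\chi$ contribute to the trace. Such a $\chi$ extends to the coset $\Gamma_\bN\Phi$. By class field theory and the choice of $m$, it defines a ray class character. Put $\phi(g)=\chi(g)^{-1}\operatorname{tr}(g\mid W_\chi)$.

Computing the trace in a basis of translates of eigenvectors, we see that $\phi$ is a sum of functions each of which depends only on the restriction of $g$ to some set of at most $nR$ coordinates. Average over conjugation by $\Gamma_\bN$. Then $\phi(g)$ becomes a linear combination of the numbers of embeddings into $g$ of certain patterns. Each pattern is a disjoint union of chains and of cycles of given types, with at most $nR$ arrows in total.

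Chains can be eliminated. Delete the last vertex of a chain. An embedding of the smaller pattern extends to the original one, unless $g$ sends the new endpoint to the first vertex of some chain. The exceptional cases are counted by patterns with fewer vertices and no more arrows. Isolated vertices only contribute constant factors. By induction, $\phi(g)=\sum_\fd\lambda(\fd)$, where $\fd$ runs over sets of cycles of $g$ of total length at most $nR$ and $\lambda(\fd)$ depends only on their types.

Any collection of cycles $\fd$ of total length at most $nR$ can be completed to an element $g_\fd$ by cycles longer than $nR$. Then $\phi(g_\fd)=\sum_{\fd'\subset\fd}\lambda(\fd')$, and M\"obius inversion gives $|\lambda(\fd)|\leq2^{nR}h^N$.
\end{proof}

Let $\EE_c$ denote the mean over the $\FF_q$-points of a ray class $c$. In large degree, $\EE_cr=0$ unless $c$ is the norm of a ray class of $L$. If it is a norm, $\EE_cr$ is a positive constant independent of $c$, by Riemann--Roch on $\Xi$ and $\Theta$. Put
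\begin{gather*}
\kappa=\prod_{v\notin S}\Big(1+\frac{\omega_v\nu_v}{q_v}\Big)\prod_{\fp\mid v}\big(1-|\fp|^{-1}\big),\qquad
\kappa'=\prod_{v\notin S}\Big(1+\sum_{\fp\mid v}\frac{\nu(\fp)r(\fp)}{q_v}\Big)\prod_{\fP\mid v}\big(1-|\fP|^{-1}\big),\\
\gamma(\fd)=\frac{\nu(\fd)}{|\fd|}\prod_{v\mid N_{K/k}\fd}\Big(1+\frac{\omega_v\nu_v}{q_v}\Big)^{-1}.
\end{gather*}

\begin{lemma}\label{l:means}
Let $c$ be a ray class over $\FF_q$ of multidegree $\bN$, and let $\fd$ be reduced with $\deg\fd\leq nR$. Then
$$
\EE_c(\nu\1_{\fd\leq\Delta})-\kappa\gamma(\fd)\lesssim q^{-H/6},\qquad
\EE_c(\nu r)-\kappa'\,\EE_cr\lesssim q^{-H/6},\qquad
\EE_c(\nu r^\flat)\lesssim q^{-R/3}.
$$
\end{lemma}

\begin{proof}
Consider the polynomial ring with one variable for each type of cycle, equipped with the $\ell^1$-norm. A class function on $\Gamma_\bN\Phi$ is a linear form on the part of multidegree $\bN$. Let $\mathsf m_\Delta$ be the average of the monomials of those $g$ that fix a point above $\Delta$, so that trace functions are obtained by applying characters to $\mathsf m_\Delta$. We have $\mathsf m_{\Delta+\Delta'}=\mathsf m_\Delta\mathsf m_{\Delta'}$ for disjoint divisors. The cycle index formula gives
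$$
\sum_{j\geq0}\mathsf m_{j\fp}X^j=\exp\Big(\sum_{j\geq1}\mathsf p_{\fp,j}X^j/j\Big),
$$
where $\mathsf p_{\fp,j}$ is the type of a single cycle running $j$ times round $\fp$. The coefficients of the inverse series have norm at most $1$. In formal series over effective divisors we therefore have
\begin{equation}\label{eq:euler}
\sum_\Delta\nu(\Delta)\mathsf m_\Delta[\Delta]=\Big(\sum_\fe\mathsf e_\fe[\fe]\Big)\Big(\sum_\Delta\mathsf m_\Delta[\Delta]\Big),
\qquad\sum_\fe\|\mathsf e_\fe\|\,|\fe|^{-2/3}\ll1.
\end{equation}
The bound holds because $\nu_v=1+O(1/q_v)$, which makes the factor at $v$ of the last sum $1+O(q_v^{-4/3})$.

Apply the character of $W^\flat$ and sum over $c$. The class $c-\fe$ has $O(\#c/|\fe|)$ elements, so the terms with $\deg\fe>R-J$ contribute $\lesssim q^{-R/3}$ to the mean. Let $\deg\fe\leq R-J$ and let $\mathsf p$ be a monomial in $\mathsf e_\fe$. The value of the character at $\mathsf p\,\mathsf m_\Delta$, as a function of $\Delta\in c-\fe$, is the trace function of a sheaf that is geometrically attached to the restriction of $W^\flat$. Its sum over $c-\fe$ is zero by \eqref{eq:restrict}, Lemma \ref{l:ambient} and the trace formula. This proves the third estimate.

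The characters of the representations $W$ define a ring homomorphism. It sends $\sum\mathsf e_\fe[\fe]$ to $\prod_v(1+\sum\nu(\fp)r(\fp)[\fp])\prod_\fP(1-[N_{L/K}\fP])$, which is supported on norms. If $\fe$ is a norm with $\deg\fe\leq H/2$, then $\#(c-\fe)=\#c/|\fe|$ and $\EE_{c-\fe}r=\EE_cr$. Bounding the remaining terms by \eqref{eq:euler} gives the second estimate.

The first estimate follows in the same way. One replaces every $\mathsf m_\Delta$ by $1$, and replaces the Euler factor below each $\fp\leq\fd$ by $\nu(\fp)[\fp]$. This changes the bound in \eqref{eq:euler} by a factor $\lesssim1$. (If $\nu(\fd)=0$, both terms vanish.)
\end{proof}

\section{Lattices and their degenerate sections}\label{s:technical}

This section introduces the class of spaces over which we shall induct, and contains two estimates for $U_d$. We work over $\Fb$ and write $u$ for a uniformiser at a point $v\in C$.

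\begin{definition}\label{d:lattice}
A \emph{lattice} consists of a vector bundle $\cE$ of rank $2$ on $C$, a surjection $z:\pi^*\cE\to\cM$ onto a line bundle on $\Theta$, and a finite set $T\supset S$ of points of $C$, such that:
\begin{enumerate}
\item for $v\notin T$, the kernels of $z$ at the $n$ points above $v$ are distinct lines in $\cE|_v$;
\item for $v\in T$, the stalk $\cE_v$ has a basis $e_1,e_2$ with $z(e_2)\in u^{m_v}z(e_1)\cO_\Theta$, where $m_v=m$ for $v\in S$ and $m_v=1$ otherwise.
\end{enumerate}
It is \emph{$A$-positive} if $H^1(C,\cE(-E))=0$ for all effective $E$ of degree at most $A$.
\end{definition}

For $\x\in H^0(\cE)$, let $F(\x)$ be the norm of $z(\x)$ and let $a_v=\ord_vF(\x)$. The \emph{degenerate part} $Q(\x)$ is the sum of the divisors $a_vv$ over the points with $a_v\geq2$ or $v\in T$. Put $M(\x)=\deg Q(\x)$, with $M(\x)=\infty$ if $F(\x)=0$. This function is upper semicontinuous on $\bP=\PP(H^0(\cE))$. Let $\bP_M$ be its level sets and let $U=\bP_0$.

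Our basic example has $T=S$ and $z(x,y)=x-\theta y$. Its sheaf $\cE$ is the twist by $dv_0$ of the subsheaf of $k^2$ whose completed stalk is $\cO_v^2$ outside $S$, and is spanned by $(t_v,1)$ and $(u^e,0)$ at $v\in S$. Condition (2) holds when $e$ is sufficiently large, which we assume from now on. This lattice is $(H-O(1))$-positive, and $U_d$ is the cone over $U$.

\begin{lemma}\label{l:codim}
If a lattice is $2s$-positive, the locus $M(\x)>n(s-1)$ has codimension at least $s$.
\end{lemma}

\begin{proof}
For $\x$ in this locus, choose some points $v$ of $Q(\x)$ and integers $1\leq g_v\leq\lceil a_v/n\rceil$ with $\sum g_v=s$.

Suppose $v\in T$. Some point above $v$, of ramification index $\varepsilon$, has $\ord z(\x)>\varepsilon(g_v-1)$. This imposes at least $g_v$ linear conditions on $\x$ modulo $u^{g_v}$.

Suppose $v\notin T$, so that $a_v\geq2$. Either $z(\x)$ vanishes to order $g_v+1$ at a point above $v$, or it vanishes to order $g_v$ at one such point and also vanishes at another. By (1), either case imposes $g_v+1$ conditions on $\x$ modulo $u^{g_v+1}$, while $v$ moves in one parameter.

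These conditions involve a divisor of degree at most $2s$, and so they are independent.
\end{proof}

The next lemma shows that fixing the degenerate part of a section leads to another lattice.

\begin{lemma}\label{l:sub}
Let $\x\in\bP_M$ with $1\leq M<\infty$, and put $Q=Q(\x)$. Let $\cE'\subset\cE$ be generated by $\x$ and $\cE(-2Q)$. Let $\cM'=\cM(-\Delta_1)$, where $\Delta_1$ is the part of $\dv z(\x)$ above $Q$, and let $T'=T\cup Q$. Then $(\cE',z,T')$ is a lattice with line bundle $\cM'$. It is $(A-2M)$-positive if $\cE$ is $A$-positive. Its open set is
$$
U'=\{\x'\in\bP_M:\ \x'|_{2Q}\in\cO_{2Q}^*\cdot\x|_{2Q}\}.
$$
\end{lemma}

\begin{proof}
Let $v$ have multiplicity $a\geq1$ in $Q$. Since $z(\x)$ divides its norm,
\begin{equation}\label{eq:div}
z(u^{2a}\cE_v)\subset u^az(\x)\cO_\Theta.
\end{equation}
So $z$ maps $\pi^*\cE'$ onto $\cM'$. Moreover, for $\x'\in\lambda\x+u^{2a}\cE_v$, the section $z(\x')$ generates $\cM'$ above $v$ exactly when $\lambda$ is a unit. This gives the description of $U'$. The statement on positivity is clear.

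It remains to check (2) at $v$. The stalk $\cE'_v$ has a basis consisting of $\x$ and an element of $u^{2a}\cE_v$, so \eqref{eq:div} suffices unless $v\in S$ and $a<m$. In that case write $\x=x_1e_1+x_2e_2$ and $c=\ord_vx_1$. Then $c<m$, the quotient $z(\x)/(u^cz(e_1))$ is a unit, and $a=nc$. Now $\cE'_v$ has a basis $\x$, $u^be_2$ with $b\geq2a-c\geq c$, and $z(u^be_2)\in u^{b+m-c}z(\x)\cO_\Theta$.
\end{proof}

We return to $\cX(d)$. The ray class of $\Delta(x,y)$ depends only on the first $m$ coefficients of $y$ at the places of $S$. These classes are equidistributed in a coset $\cC$ of a finite subgroup of the ray class group. Put $\alpha=\prod_{v\notin S}\alpha_v(1+\omega_v\nu_v/q_v)$.

\begin{lemma}\label{l:sieve}
For $c\in\cC$ and reduced $\fd$ with $\deg\fd\leq nR$,
$$
\frac{\#\{\x\in U_d(\FF_q):\Delta(\x)\in c,\ \fd\leq\Delta(\x)\}}{\#\cX(d)}-\frac{\alpha\gamma(\fd)}{\#\cC}\lesssim q^{-H/(4n)}.
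$$
\end{lemma}

\begin{proof}
Detect square-free values by $\sum_{G^2\mid F(\x)}\mu(G)$, and truncate this sum at $\deg G\leq H/4$. The resulting congruence conditions have modulus of degree at most $H/2+nR+O(1)$, so they are exactly independent. The density of $v(F)\geq2$ is at most $(n+1)q_v^{-2}$. With the densities from Lemma \ref{l:beta}, we obtain the main term up to $O(q^{-H/8})$.

The truncation changes the summand by at most $2^N$, and only if $F=F(\x)$ has fewer than $N-H/4$ distinct geometric zeros outside $S$. In that case $\mathrm dF/F$ has at most $N-H/4+O(1)$ poles, all simple. Choose $j$ with $j\deg v_0=N-H/4+O(1)$ and a sufficiently large implied constant. Then there are $0\neq b\in H^0(\cO(jv_0))$ and $a\in H^0(\Omega^1(jv_0+S))$ with
$$
aF(\x)=b\,\mathrm dF(\x).
$$
Conversely, any solution with $b\neq0$ has $M(\x)\geq H/4-O(1)$, because $b$ vanishes at all simple zeros of $F(\x)$ outside $S$.

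These are equations of degree $n+1$ in $O(nH)$ variables $(\x,a,b)$. Let $Y$ be the closure of the projection to $\x$ of the components on which $b$ is not identically zero. By B\'ezout's inequality, the degrees of the components of $Y$ have sum $\lesssim1$. By Lemma \ref{l:codim}, $Y$ has codimension at least $H/(4n)-O(1)$. Hence $\#Y(\FF_q)\lesssim\#\cX(d)q^{-H/(4n)}$.
\end{proof}

\begin{lemma}\label{l:betti}
We have $\sum_i\dim H^i_c(U_d\otimes\Fb,\cF_W)\lesssim1$.
\end{lemma}

\begin{proof}
We use \cite[Theorem 12]{Katz}: a subscheme of $\AA^a$ defined by $b$ equations of degree at most $\delta$ has compactly supported Betti numbers with sum at most $3(\delta+2)^{a+b}$.

Our cohomology is that of the finite cover $Z\to U_d$ parametrising lifts of the reduced divisor $\Delta(\x)$ to $\Xi$. Write $\cO_{L,S}=\cO_{K,S}[Y]/(G)$. A lift is then a root of $G$ modulo $z(\x)$. Consider the equations
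$$
G(\eta)=z(\x)\eta',\qquad aF(\x)+b\,\partial F(\x)=1,
$$
together with $O(1)$ quadratic equations that invert the leading coefficients of $y$ at $S$. Let $\eta$ and $b$ range over Riemann--Roch spaces on $\Theta$ and $C$, with poles above $v_0$, that surject onto the functions on $\Delta(\x)$ and on its norm for every $\x$. Spaces of dimension $N+O(1)$ suffice. Since $z(\x)$ has fixed valuations above $S$, the quotients $\eta'$ and $a$ lie in fixed spaces of dimension $O(hN)+O(1)$.

The variety so defined is a bundle of affine spaces over $Z$, and therefore has the same total Betti number. It is given by $O(hN)+O(1)$ equations in as many variables, of degree at most $\max(h,n+1)$. The constants in $O(hN)$ are absolute.
\end{proof}

\section{Proof of Theorems \ref{t:count} and \ref{t:vanish}}\label{s:proof}

We deduce both theorems from the following statement about arbitrary lattices. In it, $\bN$ denotes the multidegree of $\cM$, and $\cF_\rho$ is pulled back along $\x\mapsto\dv z(\x)$.

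\begin{proposition}\label{p:main}
There is a constant $A_0$, depending only on $\Theta\to C$, $S$ and $m$, such that the following holds for all $s\geq0$. If a lattice is $(4ns+A_0)$-positive and $\rho$ is $(2ns+J)$-deep, then
$$
H^i_c(U,\cF_\rho)=0\qquad\text{for }i>2\dim\bP-s.
$$
\end{proposition}

\begin{proof}[Proof of Theorems \ref{t:count} and \ref{t:vanish} assuming Proposition \ref{p:main}]
For Theorem \ref{t:vanish} we may assume that $R$ is large. Apply the proposition to the basic example with $s=\lfloor(R-J)/(2n)\rfloor$ and pass to the $\mathbb G_m$-torsor $U_d\to U$.

For Theorem \ref{t:count}, take $R=\lfloor H/(16n^2)\rfloor$ again, and write $X\approx Y$ if $X-Y\lesssim q^{-H/(64n^3)}$. The sheaf $\cF_{W^\flat}$ is a direct summand of $\cF_W$, so it has weight $0$. By Theorem \ref{t:vanish}, Lemma \ref{l:betti} and Deligne's bound \cite[Th\'eor\`eme 3.3.1]{Del},
$$
\frac1{\#\cX(d)}\sum_{\x\in U_d(\FF_q)}r^\flat(\Delta(\x))\lesssim q^{-R/(4n)},
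$$
which is $\approx0$.

We expand $r^\sharp$ by Lemma \ref{l:typeI}. There are $\lesssim q^{H/(16n)}$ divisors $\fd$. Hence Lemma \ref{l:sieve} and the three parts of Lemma \ref{l:means} give
\begin{align*}
\frac1{\#\cX(d)}\sum_{\x\in U_d(\FF_q)}r^\sharp(\Delta(\x))
&\approx\frac\alpha{\#\cC}\sum_{c\in\cC}\sum_\chi\chi(c)\sum_\fd\lambda_\chi(\fd)\gamma(\fd)\\
&\approx\frac\alpha{\kappa\,\#\cC}\sum_{c\in\cC}\EE_c(\nu r^\sharp)
\approx\frac{\alpha\kappa'}\kappa\cdot\frac1{\#\cC}\sum_{c\in\cC}\EE_cr.
\end{align*}
By Lemma \ref{l:beta}, $\alpha\kappa'/\kappa=\prod_v\beta_v$. Let $\beta_S$ be the last average. Changing $d$ by $h!$ translates $\cC$ by a norm, so $\beta_S$ is independent of $d$ for large $d$. The error has the stated size once $q\geq C_0^{128n^3}$.

Finally assume \eqref{eq:local}. Choose $(x,y)\in\cX(d)$ with $y\equiv1\pmod{u^m}$ at $v\in S\setminus\{v_0\}$ and $u^dy\equiv1\pmod{u^m}$ at $v_0$. Since $u^d$ is a local norm, weak approximation gives $\xi\in L^*$ with
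$$
\frac{x-\theta y}{b\,N_{L/K}(\xi)}\equiv1\pmod\fm,\qquad b=(b_i).
$$
The divisor of $b$ outside $S$ is a norm. Therefore the ray class of $\Delta(x,y)$ is a norm, and $\beta_S>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
We use induction on $s$, the case $s=0$ being trivial. Put $D=\dim\bP$, so that $D\geq s$, and ignore Tate twists. We shall extend $\cF_\rho$ to a complex $\cB$ on $\bP$ that has no cohomology above degree $D$, and then control its restriction to $\bP\setminus U$ by the induction hypothesis.

\medskip
\emph{Construction of $\cB$.}
Let $\cV\subset\pi_*\cM$ be the subsheaf with stalk $\cO_vz(e_1)+u^m(\pi_*\cM)_v$ at $v\in S$ that agrees with $\pi_*\cM$ elsewhere. By Definition \ref{d:lattice}, $z$ embeds $\cE$ in $\cV$. Thus $\bP$ is a linear subspace of $\bA=\PP(H^0(\cV))$. Let $\iota$ be the inclusion and $b$ the codimension.

If $\cE$ is $A$-positive, then $\cE(-E)$ is globally generated for $\deg E\leq A-1$, and so $N_a\geq[\Theta_a:C](A-1)$. As $\cV\supset(\pi_*\cM)(-mS)$, a suitable choice of $A_0\geq4$ ensures that $H^1(\cV(-E))=0$ for $\deg E\leq4ns$.

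Let $\bA^\circ$ be the set of sections that do not vanish above $S$. It is the complement of one hyperplane for each $v\in S$. Let $\cG$ be the extension by zero of the pull-back of $\cF_\rho$ to $\bA^\circ$. Restriction to $\fm$ fibres $\bA^\circ$ into ray classes, so $R\Gamma(\bA,\cG)=0$ by Lemma \ref{l:ambient}. Put
$$
\cB=\iota^!\cG[2b].
$$
Since $\cG$ is lisse near $U$, we have $\cB|_U=\cF_\rho$. The complement $\bA\setminus\bP$ is a union of $b$ affine open sets of dimension $D+b$, so its cohomological dimension is at most $D+2b-1$. Therefore
\begin{equation}\label{eq:artin}
H^i(\bP,\cB)=0\qquad(i>D).
\end{equation}
The local form of Artin's theorem \cite[\S4.1]{BBD} says that $!$-restriction to a hypersurface raises the upper perverse degree by at most one. Applying it $b$ times gives
\begin{equation}\label{eq:support}
\operatorname{codim}\operatorname{supp}\cH^j(\cB)\geq j.
\end{equation}

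\medskip
\emph{Behaviour in codimension one.}
We claim that
\begin{equation}\label{eq:codim1}
\operatorname{codim}\operatorname{supp}\cH^1(\cB)\geq2.
\end{equation}
By counting conditions as in Lemma \ref{l:codim}, every $\x$ outside a subset of codimension $2$ is of one of the following kinds:
\begin{itemize}
\item[(a)] $\dv z(\x)$ avoids $S$ and is reduced, except for at most one double point;
\item[(b)] at one $v\in S$ the coefficient of $e_1$ in $\x$ has a simple zero, and the rest of $\dv z(\x)$ is reduced and avoids $S$.
\end{itemize}
It suffices to find, \'etale locally at $\x$, a finite map $\varphi:\bA'\to\bA$ with the following properties. Both $\bA'$ and $\bP'=\varphi^{-1}(\bP)$ are smooth, and $\cG$ is a direct summand of a sum of copies of $\varphi_*j_!\Ql$, where $j$ removes a smooth, possibly empty, divisor transversal to $\bP'$. Indeed, $\iota^!$ commutes with $\varphi_*$, so purity then shows that $\cB$ is concentrated in degree $0$ near $\x$.

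In case (a), if there is a double point, we take for $\bA'$ the double cover given by the incidence variety $\{(\zeta,y):\zeta(y)=0\}$ near that point. Both it and $\bP'$ are smooth, since the incidence varieties are projective bundles over $\Theta^\circ$. If there is no double point, $\cG$ is lisse.

In case (b), write a section $\zeta$ of $\cV$ near $v$ as $(f(u)+u^m\eta)z(e_1)$, where $f$ is a polynomial of degree less than $m$ and $\eta\in\cO_\Theta$. For $\zeta$ near $\x$, the polynomial $f$ has one simple root $\xi$ near $0$. This defines a map $\xi$ to $C$ that is smooth both on $\bA$ and on $\bP$, and $\xi=0$ is the boundary of $\bA^\circ$.

Let $\bA'$ be the pull-back of $\hat C\to C$ along $\xi$, localised at a point of $\hat C$ above $v$. Let that point have uniformiser $w$, ramification index $\varepsilon$ and different exponent $\delta$. Then $\bA'$ and $\bP'$ are smooth, and both have a local coordinate $w_0$ with $u(w_0)=\xi$. Under any $C$-morphism $\hat C\to\hat\Theta_a$, the function $\zeta/z(e_1)$ pulls back to
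$$
\Psi(w)=f(u(w))+u(w)^m\eta(w),
$$
which has $\varepsilon$ zeros near $w=0$. Now $w_0^m$ divides $\Psi(w_0)$, while $\Psi'(w_0)$ is a unit times $w_0^\delta$. Since $m\geq2\delta+2$, Hensel's lemma gives a zero of $\Psi$ that is defined over $\bA'$ and congruent to $w_0$ modulo $w_0^{\delta+1}$. The same holds for each of the $\varepsilon$ conjugates of $w_0$ under inertia. Two conjugates differ by a unit times $w_0^i$ with $i\leq\delta$. So we have found all the zeros, and they are distinct where $w_0\neq0$.

Thus, over $\{w_0\neq0\}$, the divisor of $\zeta$ is reduced and lifts to $\prod_a\hat\Theta_a^{N_a}$. The pull-back of $\cF_\rho$ is constant there, which proves \eqref{eq:codim1}.

\medskip
\emph{Behaviour along the strata.}
Let $1\leq M\leq ns$, let $\x\in\bP_M$, and let $U'$ be the set from Lemma \ref{l:sub}, with $\cM'$ of multidegree $\bN'$. We claim that for every $j$
\begin{equation}\label{eq:strata}
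\cH^j(\cB)|_{U'}\ \text{is a direct sum of sheaves $\cF_\sigma$, with $\sigma$ a constituent of }\rho|_{\Gamma_{\bN'}}.
\end{equation}
It is enough to prove this on the affine cones.

Let $\cV^\natural$ be the variety of pairs $(Q,\zeta)\in\Sym^MC\times H^0(\cV)$ such that the norm of $\zeta$ has divisor $Q+Q'$, with $Q'$ reduced and disjoint from $Q$ and $T$. It is \'etale over $H^0(\cV)$. Let $\cV^{\rm loc}$ be the scheme of pairs $(Q,\bar\zeta)$ with $\bar\zeta\in\cV|_{2Q}$ whose norm generates the ideal of $Q$ in $\cO_{2Q}$. Define $\cE^\natural$ and $\cE^{\rm loc}$ in the same way. We obtain a commutative square
$$
\begin{array}{ccc}
\cE^\natural&\longrightarrow&\cV^\natural\\
\big\downarrow&&\big\downarrow\\
\cE^{\rm loc}&\xrightarrow{\ \bar\iota\ }&\cV^{\rm loc}.
\end{array}
$$
Its vertical maps are smooth, because global sections of $\cE$ and of $\cV$ surject onto sections over $2Q$.

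On $\cV^\natural$ write $\dv\zeta=\Delta_1+\Delta_2$, with $\Delta_1$ above $Q$. Then
$$
\cG=\bigoplus_\sigma\cG_\sigma\otimes\cF_\sigma(\Delta_2),
$$
where $\sigma$ runs over the constituents of $\rho|_{\Gamma_{\bN'}}$. The sheaf $\cF_\sigma(\Delta_2)$ is lisse. The sheaf $\cG_\sigma$ is attached to $\Delta_1$ and the multiplicity space of $\sigma$, and is extended by zero from the locus $Q\cap S=\emptyset$.

The divisor $\Delta_1$ is the subscheme of $\pi^{-1}(2Q)$ cut out by $\bar\zeta$. Hence $\cG_\sigma$ is the pull-back of a sheaf $\bar\cG_\sigma$ on $\cV^{\rm loc}$. By smoothness of the vertical maps, the pull-back of $\cB$ to $\cE^\natural$ is, up to shift, the sum over $\sigma$ of $\cF_\sigma(\Delta_2)$ tensored with the pull-back of $\bar\iota^{\,!}\bar\cG_\sigma$.

The smooth group scheme $\cO_{2Q}^*$ over $\Sym^MC$ acts on $\cE^{\rm loc}$ and $\cV^{\rm loc}$ by multiplication, and it preserves $\Delta_1$. So $\bar\iota^{\,!}\bar\cG_\sigma$ is equivariant. Its cohomology sheaves are constant on orbits, as the orbit maps are bundles of affine spaces. By Lemma \ref{l:sub}, the cone over $U'$ maps to a single orbit. This proves \eqref{eq:strata}.

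\medskip
\emph{Conclusion.}
By \eqref{eq:artin} and the exact sequence
$$
H^{i-1}(\bP\setminus U,\cB)\longrightarrow H^i_c(U,\cF_\rho)\longrightarrow H^i(\bP,\cB),
$$
it remains to show that $H^i_c(\bP_M,\cH^j(\cB))\neq0$ with $M\geq1$ implies $i+j\leq2D-s-1$.

Let $c$ be the codimension in $\bP$ of the support of $\cH^j(\cB)|_{\bP_M}$. We have $c\geq\max(j,1)$ by \eqref{eq:support} and Lemma \ref{l:codim}, and the case $c=j=1$ is excluded by \eqref{eq:codim1}. Thus
\begin{equation}\label{eq:gain}
2c-j\geq\max(c,2).
\end{equation}

If $M>ns$, then $c\geq s+1$ by Lemma \ref{l:codim}. The trivial bound $i\leq2(D-c)$ and \eqref{eq:gain} suffice.

Let $M\leq ns$. Put $g=\max(\lceil M/n\rceil,2)$ and $s'=s+1-g$, so that $0\leq s'<s$. By Lemma \ref{l:codim} and \eqref{eq:gain} we have $2c-j\geq g$. Moreover $M\leq ng\leq2n(s-s')$. The lattices of Lemma \ref{l:sub} are therefore $(4ns'+A_0)$-positive. By \eqref{eq:restrict}, the representations $\sigma$ in \eqref{eq:strata} are $(2ns'+J)$-deep. The induction hypothesis gives
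$$
H^i_c(U',\cH^j(\cB))=0\qquad(i>2\dim U'-s').
$$

The map from $\cE^\natural$ is \'etale and bijective over the cone on $\bP_M$, so $Q(\x)$ is a morphism on $\bP_M$. Stratify $\bP_M$ by the length of the module $\cO_{2Q}\x$. On each piece, the sets $U'$ have constant dimension and are the fibres of the morphism $\x\mapsto(Q,\cO_{2Q}\x)$ to a Grassmann bundle over $\Sym^MC$. By \eqref{eq:strata}, the support of $\cH^j(\cB)$ is a union of fibres. The Leray spectral sequence now shows that $i\leq2(D-c)-s'$. Hence
$$
i+j\leq2D-(2c-j)-s'\leq2D-g-s'=2D-s-1,
$$
as required.
\end{proof}

\end{document}
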